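\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\rem}{\mathrm{rem}}
\newcommand{\Top}{\mathrm{top}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\title{A PTAS for Preemptive Weighted Flow Time\\ on a Constant Number of Identical Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weighted flow time measures how long jobs stay in a system, taking their importance into account. We study its offline version on $m$ identical machines, where jobs have release times and may be preempted and migrated. For one machine, Armbruster, Rohwedder, and Wiese [STOC 2023] found a PTAS. For constant $m\ge2$, the best published result is a quasi-polynomial time approximation scheme by the same authors [SOSA 2024], which needs quasi-polynomially bounded processing times. They left open whether even a constant factor is achievable in polynomial time on two machines.

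We give a deterministic polynomial time $(1+\epsilon)$-approximation algorithm for every constant $m$, with no restriction on the input numbers. From the single machine PTAS we take the idea that a dynamic program needs to know only constantly many maximum deficits of a partial solution. The geometric problem behind that PTAS is specific to one machine. In its place we prove that a near-optimal schedule can be cut recursively at times at which the relevant unfinished jobs, together with their exact remaining processing times, can be described with $O(\log n)$ bits.
\end{abstract}

\section{Introduction}

When jobs arrive over time, a basic measure for the quality of a schedule is the weighted time that they spend in the system. We consider this objective on $m$ identical machines. An instance is a set $J$ of $n$ jobs, and job $j$ has a release time $r_j\in\N_0$, a processing time $p_j\in\N$, and a weight $w_j\in\N$. A schedule processes $j$ for $p_j$ time units, none of them before $r_j$. It may interrupt a job and continue it later on any machine. At each moment, a machine runs at most one job and a job runs on at most one machine. If $C_j$ denotes the completion time of $j$, then $C_j-r_j$ is its flow time, and we want to minimize the cost $\sum_{j}w_j(C_j-r_j)$.

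Already for $m=1$ the problem is strongly NP-hard~\cite{LLLR84}, and its approximability was one of the ten open problems of Schuurman and Woeginger~\cite{SW99}. Batra, Garg, and Kumar~\cite{BGK18} obtained a constant factor in pseudo-polynomial time, and Feige, Kulkarni, and Li~\cite{FKL19} made the running time polynomial. Rohwedder and Wiese~\cite{RW21} lowered the factor to $2+\epsilon$ via a geometric covering problem. Armbruster, Rohwedder, and Wiese~\cite{ARW23} then solved that covering problem optimally, which gave a PTAS.

Much less is known for constant $m\ge2$. Bansal~\cite{Bansal05} designed a quasi-polynomial time approximation scheme (QPTAS) for the variant without migration. With migration, the first QPTAS is due to Armbruster, Rohwedder, and Wiese~\cite{ARW24}. It works even for unrelated machines, but it assumes quasi-polynomially bounded processing times.

The authors of~\cite{ARW24} name two or constantly many machines as the natural question after the single machine PTAS, and they point out that no polynomial time $O(1)$-approximation is known there. We settle this question for identical machines with migration.

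\subsection{Our Contribution}

For all constants $m$ and $\epsilon>0$ we compute a $(1+\epsilon)$-approximate schedule in polynomial time. The algorithm is deterministic, and the input numbers may be arbitrary.

The key idea of~\cite{ARW23} is that the demands of the covering constraints are additive over time. Therefore, a dynamic program (DP) can forget its earlier decisions without any loss, provided that it keeps constantly many maximum deficits. On $m$ machines, feasibility is expressed by one constraint for every \emph{set} of jobs. We observe that these constraints have a similar additive structure. A partial solution for a time interval affects the rest of the schedule only through $m+1$ deficits, where the $k$-th deficit is its largest overload if $k$ further jobs span the interval.

However, \cite{ARW23} also relies on the fact that each single machine constraint asks only which jobs finish by one particular time. This allows the DP to decide about the same job independently at different time scales. On several machines one constraint can involve completion times of very different scales. Hence our subproblems must agree exactly on which jobs each of them handles, and a priori there are exponentially many possibilities.

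Our main technical result reduces them to polynomially many. Among jobs of equal weight one would like to postpone the largest ones. An exchange argument shows that either this is possible or there is a time at which only $O(m)$ of the jobs that we do not postpone are unfinished. At such a time we cut the schedule. Between two cuts, the postponed jobs are then determined by their number for each weight, and these numbers can be rounded up to a vector with a short encoding. Applying this recursively gives a hierarchy of cuts at a total loss of $1+\epsilon$, and the DP optimizes over all such hierarchies.

We use several further ideas from earlier work. Rounding completion times along a hierarchy with well separated scales follows~\cite{BGK18,RW21}. Ordering jobs of equal weight by size is used in~\cite{CK02}. Cutting a schedule where only low-priority work is left is classical on one machine~\cite{BLLR83}. Our encoding adapts the enumeration technique of~\cite{CK05}, and our way of charging for randomly placed cuts resembles that of~\cite{Arora98}. The reduction to polynomially bounded numbers uses the overlapping size classes of~\cite{FKL19}, but it needs a different way of merging the schedules.

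\subsection{Other related work}

With unit weights the problem is NP-hard on two machines~\cite{DLY90}. For this case, Leonardi and Raz~\cite{LR07} proved that the shortest remaining processing time rule is $O(\log\min\{n/m,P\})$-competitive, where $P=\max_jp_j/\min_jp_j$. If all jobs are released together, Bansal and Batra~\cite{BB21} achieve a constant factor for arbitrary monotone cost functions and any number of identical machines. Wiese~\cite{Wiese18} gave an approximation scheme parameterized by $m$, $\epsilon$, and the largest processing time and weight.

In the online setting with weights, Chekuri, Khanna, and Zhu~\cite{CKZ01} showed a polynomial lower bound on the competitive ratio for $m\ge2$. Constant ratios are possible if the online algorithm has faster machines~\cite{BLMP06}.

\section{Bounded Instances}

In this section we reduce to instances with small numbers. We assume that $1/\epsilon\in\N$ and that $n>m$, as otherwise each job gets its own machine. It suffices to achieve the ratio $1+O(\epsilon)$. We write $\OPT$ for the optimal cost, and $p(A)$ and $w(A)$ for the total processing time and weight of a job set $A$.

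A \emph{fragment} $(j,x,I)$ is a request to process job $j$ for the \emph{amount} $x>0$ during the interval $I$, called its \emph{window}. For a set $U$ of fragments, let $x(U)$ be their total amount and let $n_U(t)$ be the number of their windows that contain $t$. The next lemma is the minimum cut condition for Horn's flow network, combined with McNaughton's wrap-around rule between consecutive window endpoints.

\begin{lemma}[\cite{Horn74,McN59}]\label{lem:horn}
Let $S$ be a set of fragments in which fragments of the same job have disjoint windows. Then $S$ can be scheduled on $m$ machines if and only if
\begin{equation}\label{eq:horn}
x(U)\le\int\min\{m,n_U(t)\}\,dt\qquad\text{for all }U\subseteq S.
\end{equation}
In this case one can compute in polynomial time a schedule that divides $[0,\infty)$ into at most $5|S|^2$ intervals, each with a fixed set of running jobs. For integral data there is also a schedule that changes only at integral times, given by an integral maximum flow.
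\end{lemma}

\begin{lemma}\label{lem:spread}
At the loss of a factor $1+3\epsilon$, the problem reduces in polynomial time to at most $n$ instances, each with at most $n$ jobs and with $\max_jp_j/\min_jp_j\le(n/\epsilon)^{O(m/\epsilon)}$.
\end{lemma}

\begin{proof}
Let $\Gamma:=10n^5/\epsilon$ and $k:=(m+1)/\epsilon$. We try each offset $o\in\{0,\dots,k-1\}$. For each integer $i\equiv o\pmod k$ let $\mu_i:=\Gamma^{2i}$ and $J_i:=\{j:\mu_i\le p_j<\mu_{i+k+1}\}$. A job of $J_i$ is a \emph{lower} job if $p_j<\mu_{i+1}$ and a \emph{main} job otherwise. Every job is a main job of exactly one $J_i$. It is also a lower job of one set for exactly one of the $k$ offsets. For each $J_i$ that has a main job we form an instance on $J_i$, in which the processing time of each main job is increased by $n\mu_i$.

Given schedules for these instances, let $d_j$ be the latest completion time of $j$ in any of them. We verify \eqref{eq:horn} for the fragments $(j,p_j,[r_j,d_j))$. Let $U$ be a nonempty job set whose largest job is a main job of $J_i$. Then $p(U\setminus J_i)\le n\mu_i$, so $p(U)$ is at most the increased processing time of $U\cap J_i$. Hence \eqref{eq:horn} for $U$ follows from \eqref{eq:horn} for $U\cap J_i$ in instance $i$. We obtain a schedule for $J$ that costs at most as much as the given schedules together.

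It remains to bound the optimum of instance $i$. Write $\mu=\mu_i$. Let $\omega$ be the largest weight of a job in $J_i$ with $p_j\ge\Gamma\mu$, and let $H:=\{j\in J_i:w_j>\omega\}$. The jobs in $H$ are lower jobs and $p(H)\le n\Gamma\mu$. Restrict an optimal schedule for $J$ to $J_i$. By Lemma~\ref{lem:horn} we may assume that it consists of at most $5n^2$ intervals, the last of which is infinite and empty. Call an interval \emph{good} if its length is at least $n^2\mu$ and no job of $H$ runs in it. The other intervals have total length at most $p(H)+5n^4\mu<\Gamma^2\mu$. Thus each main job runs in some good interval, and we lengthen this part of the schedule by $n\mu$.

Now we place the parts from the good intervals, in their old order, consecutively into the union of the good intervals. No part starts earlier than before. Since we added at most $n^2\mu$ in total, each finite part ends at most $n^2\mu$ after the start of the next good interval. The delays of the ends of these parts therefore sum to at most $p(H)+10n^4\mu$. Each part contains at most $m$ jobs, each of weight at most $\omega$. So the cost grows by at most
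\[
m\omega\,p(H)+10mn^4\omega\mu\ \le\ m\sum_{j\in H}w_jp_j+\epsilon\omega\Gamma\mu\ \le\ m\sum_{j\in H}w_jp_j+\epsilon\sum_{j\in J_i}w_jp_j .
\]
We sum over $i$ and average over $o$. For some offset, the optima of the instances sum to at most $(1+(m+1)/k+2\epsilon)\OPT=(1+3\epsilon)\OPT$.
\end{proof}

A \emph{bounded instance} has integral release and processing times and an integral time horizon $T$ with $\max\{n,p(J)\}\le T\le(n/\epsilon)^{O(m/\epsilon)}$. Its weights are rationals in $[1,2T^2]$, and they take only $N=O(\epsilon^{-1}\log T)$ distinct values. We call $[t,t+1)$ \emph{slot} $t$. A \emph{slot schedule} gives each job $j$ exactly $p_j$ slots in $[r_j,T)$ and uses each slot for at most $m$ jobs.

\begin{lemma}\label{lem:bounded}
At the loss of a further factor $1+O(\epsilon)$, it suffices to approximate the best slot schedule of a bounded instance.
\end{lemma}

\begin{proof}
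Take an instance from Lemma~\ref{lem:spread} and round all release and processing times up to multiples of $\eta:=\epsilon\min_jp_j/(n+2)$. We delay an optimal schedule by $\eta$, insert the additional work of each job by pausing all others, and round the completion times up to multiples of $\eta$. Each completion time grows by at most $(n+2)\eta=\epsilon\min_jp_j$. By Lemma~\ref{lem:horn}, the new completion times are met by a schedule that changes only at multiples of $\eta$. Conversely, returning to the original release times adds at most $\eta$ to each flow time. We use $\eta$ as the time unit.

If a slot is empty while a released job is unfinished, we can move work of this job into it. So we may assume of any schedule that each job finishes within $p(J)$ time units of its release. Hence the instance splits into independent parts wherever consecutive release times differ by more than $p(J)$. After a translation, $T:=n\cdot p(J)\ge n/\epsilon$ is a valid horizon for each part.

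Finally, we raise all weights to at least $\epsilon\max_jw_j/(nT)$, which adds at most $\epsilon\OPT$ to the cost of any slot schedule. We scale this threshold to $1$ and round the weights up to powers of $1+\epsilon$.
\end{proof}

From now on the instance is bounded, all schedules are slot schedules, and $\OPT$ is the least cost of a slot schedule. All intervals are half-open and have integral endpoints.

\section{Hierarchical Decomposition}\label{sec:structure}

We show that some near-optimal schedule can be cut recursively at times at which its state has a short description. The construction is needed only for the analysis. The algorithm will just enumerate the descriptions.

For an interval $I$ let $\Rel(I):=\{j:r_j\in I\}$. Given a schedule, $\rem_j(t)$ is the number of slots of $j$ in $[t,T)$. Job $j$ is \emph{pending} at time $t$ if $r_j<t<C_j$. We order the jobs by processing time, breaking ties by index, and the word \emph{larger} refers to this order. For a job set $A$, let $\Top_k(A)$ consist of its $k$ largest jobs, or of all of them if $|A|<k$. Such a set, possibly empty, is a \emph{top subset} of $A$. Its intersection with any $A'\subseteq A$ is a top subset of $A'$. We write $A^w$ for the jobs of weight $w$ in $A$.

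\paragraph*{Tiles.}
Let $a\in\N$ and $s\in\{1,2,4,\dots\}$. Consider the dyadic intervals $[iq,(i+1)q)$ with $i\in\N_0$, $q\in\{1,2,4,\dots,s\}$, and $(i+2)q\le a+1$. The inclusion-wise maximal ones are the \emph{tiles of $(a,s)$}. As in a Whitney decomposition, they get shorter towards $a$. They have the following properties.
\begin{itemize}
\item[(T1)] The tiles partition $[0,a)$. If $a'\le a$ and $s'\le s$, then every tile of $(a',s')$ lies in a tile of $(a,s)$.
\item[(T2)] If $a\ge2s$, then the tiles of length $s$ form an interval $[0,b)$ with $a-2s<b\le a$.
\item[(T3)] If slot $t$ lies in a tile of length $q$, then $a-t\ge q$. If $q<s$, then also $a-t<4q$, and at most two tiles have length $q$.
\end{itemize}
The last sentence holds because the dyadic parent of such a tile violates the defining inequality, so that $(i+2)q\le a+1<(i+4)q$.

\paragraph*{Simple vectors.}
We will describe a job set by the number of jobs that it takes from each tile and weight. These numbers can be rounded up so that few possibilities remain.

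\begin{lemma}\label{lem:counts}
Let $s\le T$ be a power of two. Let $\cQ$ be a set of intervals with lengths in $\{1,2,4,\dots,s\}$, at most four of each length. We can enumerate a set $\cK(\cQ,s)$ of $2^{O(N)}T^{O(1)}$ integer vectors, indexed by the pairs of an interval $Q\in\cQ$ and a weight $w$, with the following property. For every vector $k$ with entries in $\{0,\dots,n\}$ there is a $k'\in\cK(\cQ,s)$ with $k'\ge k$ and
\[
\sum_{Q,w}k'(Q,w)\,w\,|Q|\ \le\ 4\sum_{Q,w}k(Q,w)\,w\sqrt{s|Q|}.
\]
\end{lemma}

\begin{proof}
Let $\gamma_Q:=\lfloor\sqrt{s/|Q|}\rfloor$ and $\pi(Q,w):=w|Q|\gamma_Q\le w\sqrt{s|Q|}$. For each $Q$, split the $N$ pairs $(Q,w)$ into $\lceil N/\gamma_Q\rceil$ bundles of at most $\gamma_Q$ pairs. By a geometric sum, the total number of bundles is $\Delta=O(N+\log T)$.

For $k=0$ take $k'=0$. Otherwise let $V:=\sum_{Q,w}k(Q,w)\pi(Q,w)$, and let $V_B$ be the contribution of bundle $B$. Choose $\xi=2^i\in[V/\Delta,2V/\Delta)$ with $i\in\mathbb Z$, and let $z_B:=\lceil V_B/\xi\rceil$. Then $\sum_Bz_B\le2\Delta$. For $(Q,w)\in B$ set $k'(Q,w):=\lfloor z_B\xi/\pi(Q,w)\rfloor\ge k(Q,w)$. Each pair in $B$ contributes at most $z_B\xi/\gamma_Q$ to the left-hand side, so this side is at most $2\Delta\xi\le4V$.

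The vector $k'$ is determined by $\xi$ and $(z_B)_B$. There are $O(\log T)$ options for $\xi$ and at most $\binom{3\Delta}{\Delta}\le8^\Delta$ options for $(z_B)_B$.
\end{proof}

We define three families of job sets.
\begin{itemize}
\item $\cF_0$ contains the sets $\Rel(I)\cap\bigcup_{Q,w}\Top_{k(Q,w)}(\Rel(Q\cap B)^w)$. Here $a,s\le T$, the intervals $I\subseteq[0,T)$ and $B\subseteq[a-4s,a)$ are arbitrary, $Q$ ranges over the set $\cQ$ of tiles of $(a,s)$ that meet $B$, and $k\in\cK(\cQ,s)$. By (T3), $\cQ$ has at most four tiles of each length.
\item $\cF_1$ contains the sets $A\setminus(A'\cup Y)$ with $A,A'\in\cF_0$ and $|Y|\le m$.
\item $\cF_2$ contains the sets $A\cup\bigcup_w\Top_{k(w)}(R^w)$ with $A\in\cF_0$, $R\in\cF_1$, and $k\in\cK(\{[0,1)\},1)$.
\end{itemize}
All three families contain $\emptyset$. An integer vector $y$ with $0\le y_j\le p_j$ for all $j$ is \emph{simple} if there is a set $A\in\cF_1\cup\cF_2$ such that $y_j=p_j\cdot\mathbf 1[j\in A]$ for all but at most $6m+2$ jobs. We can enumerate all simple vectors in time $2^{O(N)}T^{O(m)}=T^{O(m+1/\epsilon)}$.

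\paragraph*{Decompositions.}
A \emph{$K$-decomposition of depth $h$} of a schedule consists of the following.
\begin{itemize}
\item Partitions $\cP_0=\{[0,T)\},\cP_1,\dots,\cP_h$ of $[0,T)$ into intervals, each refining the previous one. We call these intervals \emph{pieces} and their endpoints \emph{cuts}. For a cut $c>0$, let $I_c$ be the longest piece ending at $c$.
\item Numbers $\lambda_0,\dots,\lambda_h$ with $\lambda_{\ell-1}\le K\lambda_\ell$ and $\lambda_h\le K$, such that the pieces in $\cP_\ell$ have length at most $\lambda_\ell$.
\item For each cut $c$, a set $\In(c)$ of jobs that are pending at $c$. Intuitively, they are handed over to the pieces starting at $c$. For a cut $u$ and any $v>u$ we define $J([u,v)):=\In(u)\cup\Rel([u,v))$.
\end{itemize}
Let $\alpha^c$ and $\beta^c$ arise from the vector $\rem(c)$ by setting the entries outside of $\In(c)$ and $J(I_c)$, respectively, to zero. For each cut $c>0$ we require that $\In(c)\subseteq J(I_c)$ and that $\alpha^c$ and $\beta^c$ are simple.

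Let $L_\ell$ be the set of jobs $j$ with $j\in J(I)\setminus J(I')$, where $I\in\cP_{\ell-1}$ and $I'\in\cP_\ell$ contain the last slot of $j$. The DP will know the completion times of these jobs only up to $\lambda_\ell$. We therefore define the \emph{value} of the decomposition as the cost of the schedule plus $\sum_{\ell=1}^h\lambda_\ell w(L_\ell)$. Our goal is a decomposition of value at most $(1+\epsilon)\OPT$ with constant $K$.

\subsection{Invariants and exchange operations}

We start with an optimal schedule and the cuts $0$ and $T$. Then we insert cuts and modify the schedule step by step. The intervals between consecutive existing cuts are the \emph{current pieces}, and $I_c$ will be the current piece ending at $c$ right after the step that creates $c$.

We maintain a \emph{scale} $s$, which is a power of two and never increases. We also maintain \emph{deadlines} $d_j$, initially $d_j=C_j$, which satisfy $d_j\ge C_j$ between any two steps. We write $F_j:=d_j-r_j$. For each cut $c$ we keep a partition $\In(c)=R(c)\mathbin{\dot\cup}X(c)$ and a set $D(c)$. Intuitively, $D(c)$ describes the jobs that $I_c$ postpones, $R(c)$ consists of those that are handed over untouched, and $X(c)$ holds a few exceptions. For $c\in\{0,T\}$ all these sets are empty.

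For a cut $u$ and $v>u$, the \emph{regular} jobs of $[u,v)$ are $\Reg([u,v)):=R(u)\cup\Rel([u,v))$. They are partitioned into the \emph{groups} of $[u,v)$. These are the sets $R(u)^w$ and $\Rel(Q\cap[u,v))^w$ for all weights $w$ and all tiles $Q$ of $(v,s)$. The \emph{locked} jobs of a current piece $[u,v)$ are those in $\Reg([u,v))\cap D(v)$. We maintain three invariants.
\begin{itemize}
\item[(A)] For each cut $c>0$:
\begin{itemize}
\item $D(c)\subseteq\Reg(I_c)$, $D(c)\in\cF_2$, and $D(c)\cap\Rel(I_c)\in\cF_0$;
\item $\rem_j(c)=p_j\cdot\mathbf 1[j\in D(c)]$ for all but at most $6m+2$ jobs $j\in J(I_c)$;
\item $R(c)\subseteq D(c)\cap\Rel(I_c)$, $R(c)\in\cF_1$, and no job of $R(c)$ is processed before $c$;
\item $X(c)$ consists of at most $3m+1$ jobs of $J(I_c)$ that are pending at $c$.
\end{itemize}
\item[(B)] The locked jobs of a current piece $[u,v)$ have $d_j\ge v$, and they form a top subset of each of its groups.
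\item[(C)] If a current piece $I$ lies in $I_c$, then all jobs of $\Reg(I)\cap D(c)$ are locked in $I$.
\end{itemize}
The invariants hold initially, and by (T1) they survive a decrease of $s$. Invariant (A) implies the requirements on $\In(c)$, $\alpha^c$, and $\beta^c$. Since $R(c)\subseteq\Rel(I_c)$, a regular job of a current piece is also regular in every earlier piece that contains this piece.

For the rest of this subsection and the next one, fix a current piece $[u,v)$ and an integer $a$, the \emph{anchor}, with
\[
u+2s\le a\le\min\{u+4s,\ v-s\}.
\]
Let $A:=\Reg([u,a))$, so that $J([u,a))=A\cup X(u)$. Unless stated otherwise, ``locked'' refers to $[u,v)$ and ``group'' refers to $[u,a)$. A job $j\in J([u,a))$ is \emph{late} if $C_j>a$. For $j\in A$ let $e_j:=\max\{u,r_j\}$. Such a job is not processed before $e_j$.

Our first operation moves a set of jobs into the background.

\begin{lemma}\label{lem:shift}
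Let $Y\subseteq A$. Call the jobs of $Y$ and the late jobs \emph{background} jobs, and the other jobs of $J([u,a))$ \emph{foreground} jobs. We can exchange slots in $[u,a)$ among these jobs so that no foreground job finishes later and the following holds. If more than $m$ background jobs are processed during an interval $[t_1,t_2)\subseteq[u,a)$, then at some integral time $t$ with $t_1<t<t_2$ at most $m$ foreground jobs are pending.
\end{lemma}

\begin{proof}
Suppose that there are slots $\tau<\tau'$ in $[u,a)$, a background job that runs in $\tau$ but not in $\tau'$, and a foreground job released by time $\tau$ that runs in $\tau'$ but not in $\tau$. Then we exchange these two slots between the two jobs. This moves foreground work to an earlier slot, so after finitely many exchanges none is possible.

Call a slot $\tau$ in $[u,a)$ \emph{clear} if every foreground job pending at $\tau+1$ runs in $\tau$. Slot $a-1$ is clear. We claim that a background job $j$ that runs in a slot $\tau$ of $[u,a)$ also runs in the first clear slot $\tau^*\ge\tau$. If $\tau$ is not clear, some foreground job is pending at $\tau+1$ and does not run in $\tau$. Let $\tau'$ be its next slot. Then $\tau'\le\tau^*$, because $\tau^*$ is clear. Since no exchange is possible, $j$ runs in $\tau'$. The claim follows by induction on $\tau^*-\tau$.

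If no slot in $[t_1,t_2-1)$ is clear, then all background jobs processed during $[t_1,t_2)$ run in one common slot, so there are at most $m$ of them. Otherwise, take $t=\tau+1$ for a clear slot $\tau$ in $[t_1,t_2-1)$.
\end{proof}

We call this operation a \emph{shift of $Y$}. It does not change the completion time of any late job, but jobs of $Y$ may miss their deadlines afterwards.

The second operation is a \emph{swap} of two unlocked jobs $j,j'$ from the same group. It requires that $j$ is late, that $j'$ is larger than $j$ and not late, and that $j'$ is not processed before $e_j$. Let $y:=\rem_j(a)$. Before time $a$, job $j$ has $p_j-y$ slots and job $j'$ has at least $p_j$ slots. So there are $y$ slots of $j'$ in which $j$ does not run. We give them to $j$, and we give the slots of $j$ in $[a,T)$ to $j'$. Now $j'$ is late and $j$ is not. We raise $d_{j'}$ to $a$ if it is smaller, and then we exchange $d_j$ and $d_{j'}$. Afterwards both deadlines are at least $a$, and $j'$ has the old completion time and deadline of $j$. Finally, we replace $j$ by $j'$ in all sets $X(c)$ with $c>a$.

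\begin{lemma}\label{lem:preserve}
Shifts and swaps preserve (A), (B), and (C). They also preserve $w(L_\ell)$ for every partition $\cP_\ell$ that has already been completed.
\end{lemma}

\begin{proof}
A shift moves work only within a current piece. Hence it changes no vector $\rem(c)$ at a cut and no set $L_\ell$.

Consider a swap. We first show that neither $j$ nor $j'$ lies in $D(c)$ for a cut $c>a$. Let $c$ be the smallest counterexample and $I_c=[c',c)$. If $I_c\supseteq[u,v)$, then the job is locked by (C), a contradiction. Otherwise $c'\ge v$. Then the job lies in $\Reg(I_c)$ and is released before $c'$. So it lies in $R(c')\subseteq D(c')$, which contradicts the choice of $c$.

Thus, at each cut $c>a$ the swap applies the transposition of $j$ and $j'$ to $\rem(c)$ and $\In(c)$, and this transposition fixes $R(c)$ and $D(c)$. The set $J(I)$ of any current or earlier piece $I$ ending after $a$ is transposed as well. Indeed, either $I$ starts after $a$, or it contains $[u,v)$, in which case $J(I)$ is unchanged and contains both jobs. Nothing changes at the cuts $c\le u$. Hence (A) and (C) are preserved. The two jobs have the same weight and they exchange the pieces that contain their last slots, so $w(L_\ell)$ is preserved.

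For (B), note that $j$ and $j'$ can be locked only in pieces ending by time $u$, and that their new deadlines are at least $a$.
\end{proof}

\subsection{Cutting near an anchor}

Let $b$ be as in (T2), and note that $b>u$. The cost of cutting near $a$ will be proportional to
\[
\Lambda:=\sum_{j\in A:\,d_j>a}w_j\sqrt{s\cdot\min\{s,a-r_j\}},
\]
evaluated before the step. We call a function \emph{tame} if it is $6$-Lipschitz and takes values in $[0,s]$.

\begin{lemma}\label{lem:step}
We can modify the schedule and the deadlines and insert new cuts in $(u,a]$ such that afterwards all deadlines are met, (A)--(C) hold, and the following is true.
\begin{enumerate}
\item[(i)] The last new cut is at least $b$. For each new cut $c$, the set $R(c)$ consists of unlocked jobs released in $[b,c)$.
\item[(ii)] The only modifications are shifts, swaps, and raising deadlines of unlocked jobs in $A$ to values at most $a$.
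\item[(iii)] The sum $\sum_jw_jF_j$ increases by $O(m\Lambda)$, and so does $\sum_jw_j\chi(F_j)$ for every tame function $\chi$.
\item[(iv)] For each new cut $c$, every job of $J(I_c)\setminus\In(c)$ that is pending at $c$ has $F_j\ge s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $j\in A$ \emph{near} if $r_j\ge b$ and \emph{far} otherwise. A group contains only near or only far jobs. Let $q_j:=s$ if $j$ is far, and otherwise let $q_j$ be the length of the tile of $(a,s)$ that contains $r_j$. By (T3) and $a-u\le4s$,
\begin{equation}\label{eq:q}
q_j\le\min\{s,a-r_j\}\qquad\text{and}\qquad a-e_j\le4q_j .
\end{equation}
We build a set $Z\subseteq A$ of postponed jobs and consecutive intervals starting at $u$, called \emph{blocks}. A job $j\in A$ \emph{belongs} to an interval if $e_j$ lies in it.

\emph{Forming the blocks.} Initially, $Z$ is the set of locked jobs in $A$, and $t:=u$. While $A\setminus Z$ contains a late job, we perform the following round. Let $j$ be such a job with the smallest $e_j$, breaking ties by index. Consider the jobs $i\notin Z$ in the group of $j$ that satisfy $e_i\ge t$. We will maintain that $j$ is one of them. Let $E$ consist of the $m+1$ largest of them, or of all if there are fewer.
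\begin{enumerate}
\item If $E$ contains a late job, we add $E$ to $Z$ and the round ends.
\end{enumerate}
Otherwise, $E$ consists of $m+1$ jobs that are larger than $j$ and not late. We shift $Z\cup E$ and distinguish two more cases.
\begin{enumerate}
\setcounter{enumi}{1}
\item If some $j'\in E$ is not processed before $e_j$, we swap $j$ and $j'$ and add $E$ to $Z$.
\item Otherwise all jobs of $E$ are processed during $[t_1,e_j)$, where $t_1:=\min_{i\in E}e_i\ge t$. Lemma~\ref{lem:shift} gives a time $t'$ with $t_1<t'<e_j$ at which at most $m$ foreground jobs are pending. We declare $[t,t')$ a block. If $j$ is far, we set $t:=t'$ and continue. If $j$ is near, we add $E$ to $Z$ and stop.
\end{enumerate}
If the loop ends because $A\setminus Z$ contains no late job, we declare $[t,a)$ a block.

Since $t'<e_j$ in case~3, all late jobs of $A\setminus Z$ always belong to $[t,a)$, as promised. Cases~1 and~2 reduce the number of these jobs, and case~3 increases $t$ or stops, so the loop terminates. Let $t^*$ be the end of the last block. Then $t^*\ge b$, all other blocks end before $b$, and every late job of $A$ that belongs to $[u,t^*)$ lies in $Z$.

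Within each group, $Z$ always forms a top subset of the jobs belonging to $[t,a)$. This holds initially by (B) and (T1), and it is preserved by adding $E$ and by increasing $t$. Consequently, in the end $Z$ forms a top subset of the jobs of each group that belong to any one block.

In each group, the number of rounds that add jobs to $Z$ is at most the initial number of its unlocked late jobs. Both these jobs and the locked jobs have $d_j>a$. Hence \eqref{eq:q} gives $\sum_{j\in Z}w_j\sqrt{sq_j}\le(m+1)\Lambda$.

\emph{Rounding.} For each block $B$, we apply Lemma~\ref{lem:counts} to the tiles that meet $B$ and the numbers $k(Q,w)=|Z\cap\Rel(Q\cap B)^w|$. We add the sets $\Top_{k'(Q,w)}(\Rel(Q\cap B)^w)$ to $Z$. In the same way we enlarge $Z\cap R(u)$, using $\cK(\{[0,1)\},1)$. Now
\begin{equation}\label{eq:Z}
\sum_{j\in Z}w_jq_j\le4(m+1)\Lambda .
\end{equation}
We perform a last shift of $Z$. From now on, foreground and background refer to this shift.

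We claim that at most $2m+1$ foreground jobs are pending at the end $t'$ of each block. This is clear for $t'=a$. Otherwise the block was declared in case~3. At that moment, at most $m+|E|=2m+1$ jobs of $J([u,a))\setminus Z$ were pending at $t'$ and not late. A job released before $t'$ is not put into $E$ or swapped in a later round. So it is never delayed again unless it lies in $Z$, and the claim follows.

\emph{Inserting the cuts.} The new cuts are the integers in $(u,t^*]$ at which at most $2m+1$ foreground jobs are pending, up to and including the first one that is at least $b$. Let $c$ be a new cut and $I_c=[c',c)$. By the claim, $I_c$ lies within one block. By Lemma~\ref{lem:shift}, at most $m$ background jobs are processed during $I_c$. We define
\begin{itemize}
\item $D(c)$ as the set of jobs of $Z$ that belong to $I_c$,
\item $R(c)$ as the set of unlocked near jobs of $D(c)$ that are not processed before $c$, and
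\item $X(c)$ as the set of jobs pending at $c$ that are foreground jobs or unlocked near jobs of $D(c)\setminus R(c)$.
\end{itemize}
This gives (i). Only the last new cut can have $R(c)\neq\emptyset$, so $\Reg(I_c)$ consists of the jobs of $A$ that belong to $I_c$.

We verify (A) for $c$. The rounding ensures that $D(c)\in\cF_2$ and $D(c)\cap\Rel(I_c)\in\cF_0$. At most $m$ jobs of $D(c)$ are processed before $c$. Thus $R(c)$ arises from $D(c)\cap\Rel([b,c))\in\cF_0$ by removing $D(v)\cap\Rel(I_v)\in\cF_0$ and at most $m$ other jobs, and so $R(c)\in\cF_1$. Also, $|X(c)|\le(2m+1)+m$. A foreground job pending at $c$ is released in $I_c$ or lies in $\In(c')$, so $X(c)\subseteq J(I_c)$. Each job of $J(I_c)$ lies in $D(c)$, is a foreground job, or lies in $X(c')$. These three kinds contribute at most $m$, $2m+1$, and $3m+1$ exceptions to the equation for $\rem(c)$, which is $6m+2$ in total.

We raise the deadlines of all jobs in $Z$ to at least $a$. Then (B) holds for $I_c$, since by (T1) each group of $I_c$ lies in a group of $[u,a)$, and its jobs belong to one block. It also holds for the remaining piece $[c^*,v)$, where $c^*$ is the last new cut, because $R(c^*)$ is disjoint from $D(v)$. A regular job of any resulting piece was regular in $[u,v)$, and if it was locked there then it is still locked. This gives (C).

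For (iv), let $j\in J(I_c)\setminus\In(c)$ be pending at $c$. Then $j$ is a far job of $Z$, a late job of $X(u)$, or locked. In the first two cases $d_j\ge a\ge r_j+s$. In the last case $d_j\ge v\ge a+s$.

\emph{Restoring the deadlines.} A job can miss its deadline now only if it was in $E$ in some round and does not lie in $Z$. Let $W$ be the set of these jobs. For $i\in W$ we raise $d_i$ to at least $C_i$. Since $i$ is a foreground job, $C_i\le a$, and (ii) holds.

Any round with $i\in E$ ended in case~3 with a far job $j$. So the group of $i$ is far and contains a late job. The number of late jobs in a group never changes, and therefore $w_i\le\Lambda/s$. If $i$ does not belong to the block declared in that round, then $i$ lies in $E$ again in the next round, because $j$ and $Z$ stay the same and the set of candidates only shrinks. It follows that $i$ belongs to some block and lies in $E$ in the round that declares this block. Hence at most $m+1$ jobs of $W$ belong to each block. In addition, at most $2m+1$ jobs of $W$ are pending at the end of each block. So each slot lies in at most $3m+2$ of the intervals $[e_i,C_i)$ with $i\in W$, and
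\begin{equation}\label{eq:W}
\sum_{i\in W}w_i(C_i-e_i)\le(3m+2)\cdot4s\cdot\Lambda/s=O(m\Lambda).
\end{equation}

\emph{Cost.} All jobs $j\in A$ have $d_j>e_j$ throughout. So the deadline of a job $j\in Z$ is raised by at most $a-e_j\le4q_j$, and this includes the raise within a swap. By \eqref{eq:Z} and \eqref{eq:W}, the total weighted amount of all raises is $O(m\Lambda)$. Exchanging two deadlines in a swap does not change $\sum_jw_jF_j$. It changes $\sum_jw_j\chi(F_j)$ by at most $12w_{j'}q_{j'}$. For near jobs this holds because their release times differ by less than $q_{j'}$, and for far jobs because $0\le\chi\le s$. Each swap has its own job $j'\in Z$, so \eqref{eq:Z} completes the proof of (iii).
\end{proof}

\subsection{Choosing anchors and scales}

To obtain the next partition, we apply Lemma~\ref{lem:step} at equally spaced anchors. Relative to its flow time, a job pays little for this if $F_j$ is much smaller or much larger than $s$. We measure this by
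\[
\varphi_s(F):=\min\{s,\ F^{3/2}/s^{1/2}\}\qquad\text{and}\qquad\Phi_s:=\sum_jw_j\varphi_s(F_j).
\]

\begin{lemma}\label{lem:level}
There is a number $\kappa=O(m)$, $\kappa\ge1$, with the following property. Suppose that the current pieces form $\cP_{\ell-1}$ and that the scale is $s$. Maintaining the invariants, we can construct a partition $\cP_\ell$ with pieces of length at most $5s$ such that $5s\cdot w(L_\ell)\le\kappa\Phi_s$. Moreover, $\sum_jw_jF_j$ and each sum $\sum_jw_j\chi(F_j)$ with tame $\chi$ increase by at most $\kappa\Phi_s$. Here $\Phi_s$ is evaluated before the construction.
\end{lemma}

\begin{proof}
We treat the pieces $I=[u_0,v)\in\cP_{\ell-1}$ from left to right. Choose a residue modulo $2s$, and let $a_1<a_2<\dots$ be the integers with this residue in $[u_0+2s,v-s]$. We apply Lemma~\ref{lem:step} with these anchors in order, each time to the current piece $[u,v)$ ending at $v$. Let $b_i$ and $\Lambda_i$ be the values for $a_i$. The last cut of step $i$ lies in $(a_i-2s,a_i]$, so the next anchor is admissible. All resulting pieces have length at most $5s$. If there is no anchor, this holds for $I$ itself.

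By (C) and (i), a job in a set $R(c)$ is never put into another such set, since it stays locked in the current piece that contains its release time. So each job is regular in at most two pieces of $\cP_{\ell-1}$, and if there are two, it is locked in the first. In particular, by (ii) the deadlines of the jobs in $\Reg(I)$ do not change while we treat earlier pieces.

Let $A_1:=\Reg([u_0,a_1))$ and $A_i:=\Rel([b_{i-1},a_i))$ for $i\ge2$. Since $b_{i+1}>a_i$, each job lies in at most two of these sets. By (i), the set $A$ of step $i$ is contained in $A_i$, so
\[
\Lambda_i\le\sum_{j\in A_i:\,d_j>a_i}w_j\sqrt{s\cdot\min\{s,a_i-r_j\}}.
\]
The earlier steps for $I$ do not change the right-hand side. They raise deadlines to at most $a_{i-1}$, and only step $i-1$ can swap a job of $A_i$. Such a swap exchanges the deadlines of two jobs of $A_i$ with the same weight, and both have $a_i-r_j\ge s$.

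Now choose the residue uniformly at random. A job with $F_j\ge s$ contributes at most $2w_js$ to these bounds in total. A job with $F_j<s$ contributes only if an anchor lies in $(r_j,d_j)$. This has probability at most $F_j/(2s)$, and then the contribution is at most $w_j\sqrt{sF_j}$. So some residue gives $\sum_i\Lambda_i\le2\sum_{j\in\Reg(I)}w_j\varphi_s(F_j)$, and we use it. Over all pieces the values $\Lambda_i$ sum to at most $4\Phi_s$, and (iii) bounds the increases by $O(m\Phi_s)$.

Finally, let $j\in L_\ell$ and let $I\in\cP_{\ell-1}$ contain its last slot. Then there is a new cut $c$ inside $I$ such that $j$ is pending at $c$ and $j\in J(I_c)\setminus\In(c)$. This was true already after the step that created $c$, because the later steps for $\cP_\ell$ change nothing at or before $c$. By (iv) we had $F_j\ge s$ then. Job $j$ is not regular in any piece starting at or after $c$, so its deadline has not changed since. Hence $s\cdot w(L_\ell)\le\sum_jw_j\varphi_s(F_j)$ for the new deadlines. As $\varphi_s$ is tame, this is $O(m\Phi_s)$.
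\end{proof}

It remains to pick scales for which $\Phi_s$ is small.

\begin{lemma}\label{lem:structure}
Let $g:=\lceil18\kappa/\epsilon\rceil$, $K:=2^{2g}=2^{O(m/\epsilon)}$, and $h:=\lceil(\log_2T)/g\rceil$. There is a schedule that has a $K$-decomposition of depth $h$ and value at most $(1+\epsilon)\OPT$.
\end{lemma}

\begin{proof}
Let $S_\ell:=2^{g(h-\ell)}$ and $s_0:=S_0\ge T$. For $\ell=1,\dots,h$, let $s_\ell$ minimize the current value of $\Phi_s$ among the $g$ powers of two $s$ with $S_\ell\le s<S_{\ell-1}$. We construct $\cP_\ell$ by Lemma~\ref{lem:level} with scale $s_\ell$. With $\lambda_\ell:=5s_\ell$, invariant (A) shows that the result is a $K$-decomposition.

Let $\psi_\ell$ be the sum of the functions $\varphi_s$ over all $s\in\{1,2,4,\dots\}$ with $s<S_\ell$. It satisfies $\psi_\ell(0)=0$ and $0\le\psi_\ell\le S_\ell$. Its slope at $F$ is at most $\sum_{s>F}\frac32\sqrt{F/s}<6$. So $\psi_\ell$ is tame for the scale $s_\ell$. Define
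\[
\Psi_\ell:=\sum_jw_j\Big(F_j+\frac\epsilon6\psi_\ell(F_j)\Big),
\]
evaluated right after $\cP_\ell$ is completed. Then $\Psi_0\le(1+\epsilon)\OPT$, and $\Psi_h$ is at least the cost of the final schedule.

Let $\Phi$ be the value of $\Phi_{s_\ell}$ at the moment when $s_\ell$ is chosen. Replacing $\psi_{\ell-1}$ by $\psi_\ell$ in $\Psi_{\ell-1}$ decreases this sum by at least $\frac\epsilon6g\Phi\ge3\kappa\Phi$. Constructing $\cP_\ell$ then increases it by at most $2\kappa\Phi$, and $\lambda_\ell w(L_\ell)\le\kappa\Phi$. Thus $\Psi_\ell+\lambda_\ell w(L_\ell)\le\Psi_{\ell-1}$. By Lemma~\ref{lem:preserve}, $w(L_\ell)$ does not change afterwards. Summing over $\ell$ shows that the value is at most $\Psi_0$.
\end{proof}

\section{Dynamic Program}

Our DP searches over decompositions, but it computes only fragments and leaves the actual schedule to Lemma~\ref{lem:horn}. A subproblem corresponds to a piece $I$ and the simple vectors at its two ends. We solve it by concatenating subproblems for shorter intervals. Some jobs are neither finished in such an interval nor handed over to the next one. Each of them gets one fragment for the rest of its work in $I$.

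There can be many of these fragments, so we cannot remember them. This is where we use the idea of~\cite{ARW23}. The new windows do not start or end inside a shorter interval, and they have only constantly many different right endpoints. As a result, constantly many deficits capture their effect on \eqref{eq:horn} exactly.

\subsection{Definition of the DP-table}

Let $K$ and $h$ be as in Lemma~\ref{lem:structure}. There is a DP-cell $(\ell,[u,v),\alpha,\beta,f)$ for each choice of
\begin{itemize}
\item a level $\ell\in\{0,\dots,h\}$ and a nonempty interval $[u,v)\subseteq[0,T)$,
\item simple vectors $\alpha$ and $\beta$ such that all jobs in the support $\supp(\alpha)$ are released before $u$, and
\item a vector $f=(f_0,\dots,f_m)$ of integers in $[-mT,T]$.
\end{itemize}
The \emph{jobs of the DP-cell} are $\supp(\alpha)\cup\Rel([u,v))$. We set $\bar\alpha_j:=\alpha_j$ for $j\in\supp(\alpha)$ and $\bar\alpha_j:=p_j$ for $j\in\Rel([u,v))$. A \emph{solution} is a set $S$ of fragments of these jobs, with integral amounts and windows, such that
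\begin{itemize}
\item for each job $j$ of the DP-cell, its fragments have disjoint windows inside $[\max\{u,r_j\},v)$ and total amount $\bar\alpha_j-\beta_j$, and
\item the \emph{deficits} of $S$ equal $f$, that is,
\[
f_k=\max_{U\subseteq S}\Big(x(U)-\sum_{t=u}^{v-1}\min\{m,\ k+n_U(t)\}\Big)\qquad\text{for }k=0,\dots,m.
\]
\end{itemize}
Since $x(S)\le p(J)\le T$, the deficits always lie in $[-mT,T]$. Each job $j$ of the DP-cell with $\beta_j=0$ \emph{pays} $w_j(z_j-r_j)$, where $z_j$ is the right end of its last window. The cost of $S$ is the sum of these payments. In each DP-cell we store the cheapest solution that we find, if there is any.

\subsection{Filling in the DP-table}

We process the levels in decreasing order. For $\ell=h$ we try all sets of at most $mK$ fragments. For a DP-cell $(\ell,[u,v),\alpha,\beta,f)$ with $\ell<h$ we consider all \emph{compositions}. A composition consists of the following.
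\begin{itemize}
\item Times $u=c_0<c_1<\dots<c_\nu=v$, and DP-cells $(\ell+1,[c_{i-1},c_i),\alpha^{(i-1)},\beta^{(i)},f^{(i)})$ for $i=1,\dots,\nu$ that have stored solutions. Let $J^{(i)}$ be the jobs of the $i$-th DP-cell. We require $\alpha^{(0)}=\alpha$ and $\beta^{(\nu)}=\beta$. For $1\le i<\nu$ we require that $\supp(\alpha^{(i)})\subseteq J^{(i)}$, that $\alpha^{(i)}$ agrees with $\beta^{(i)}$ on $\supp(\alpha^{(i)})$, and that $\beta^{(i)}_j\ge\beta_j$ for all $j\in J^{(i)}$.
\item A set $M\subseteq\{c_1,\dots,c_\nu\}$ of at most $2K+1$ \emph{marked} times with $v\in M$.
\item For each $i<\nu$ and each $j\in J^{(i)}\setminus\supp(\alpha^{(i)})$ with $\beta^{(i)}_j>\beta_j$, a \emph{new fragment} $(j,\beta^{(i)}_j-\beta_j,[c_i,z))$ with $z\in M$ and $z>c_i$. It costs $w_j(z-r_j)$ if $\beta_j=0$, and nothing otherwise.
\end{itemize}

\begin{lemma}\label{lem:compose}
Let $S'$ be the set of new fragments of a composition, and suppose that
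\begin{equation}\label{eq:deficit}
f_k=\max_{U\subseteq S'}\Big(x(U)+\sum_{i=1}^{\nu}f^{(i)}_{\min\{m,\,k+n_U(c_{i-1})\}}\Big)\qquad\text{for }k=0,\dots,m.
\end{equation}
Then $S'$ together with any solutions of the $\nu$ DP-cells is a solution of $(\ell,[u,v),\alpha,\beta,f)$. Its cost is the total cost of these solutions and of the new fragments.
\end{lemma}

\begin{proof}
The sets $J^{(i)}$ contain only jobs of the DP-cell. Each such job $j$ lies in $J^{(i)}$ for a nonempty range of consecutive indices. Let $i^*$ be the last one. The amounts of $j$ in the $\nu$ solutions telescope to $\bar\alpha_j-\beta^{(i^*)}_j$. If $\beta^{(i^*)}_j>\beta_j$, then the new fragment of $j$ supplies the difference, and its window lies after all other windows of $j$. If $\beta_j=0$, then $j$ pays exactly once, namely for its new fragment if it has one and in the $i^*$-th solution otherwise. If $\beta_j>0$, then it never pays.

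For the deficits, fix $U\subseteq S'$. The function $n_U$ is constant on each interval $[c_{i-1},c_i)$. So we can maximize over the subsets of the $\nu$ solutions independently, and the $i$-th maximum is $f^{(i)}_{\min\{m,k+n_U(c_{i-1})\}}$.
\end{proof}

We store the cheapest solution that arises from a composition satisfying \eqref{eq:deficit} and the stored solutions of its DP-cells.

\begin{lemma}\label{lem:time}
The DP-table can be filled in time $T^{2^{O(m^2/\epsilon)}}$.
\end{lemma}

\begin{proof}
There are $T^{O(m+1/\epsilon)}$ DP-cells, and each DP-cell of level $h$ takes time $T^{O(mK)}$. Consider a DP-cell with $\ell<h$. We enumerate $M$ and build the composition from left to right. We alternate between appending a DP-cell, which must not skip a marked time, and choosing $\alpha^{(i)}$ and then the new fragments starting at $c_i$, one job at a time.

The \emph{type} of a set $U$ of new fragments is the multiset of the $m$ largest right endpoints of its windows, or of all of them if $|U|<m$. There are at most $(2K+2)^m$ types. For each $k$ and each type $\tau$ we keep a number $G(k,\tau)$. It is the maximum of the expression in \eqref{eq:deficit} over the sets $U$ of type $\tau$, using only the fragments and DP-cells chosen so far. Initially $G(k,\emptyset)=0$, and all other entries are $-\infty$. The updates are as follows.
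\begin{itemize}
\item Suppose that we add a fragment with amount $x$ and right endpoint $z$. Then $G(k,\tau)$ becomes the maximum of its old value and of all values $x+G(k,\tau')$ such that inserting $z$ into $\tau'$ and keeping the $m$ largest elements gives $\tau$.
\item Suppose that we append the $i$-th DP-cell. Then $G(k,\tau)$ increases by $f^{(i)}_{\min\{m,k+y\}}$, where $y$ is the number of elements of $\tau$ that are at least $c_i$. This is correct because all windows chosen so far start by $c_{i-1}$, and all later ones start at $c_i$ or afterwards.
\end{itemize}
In the end, \eqref{eq:deficit} says that $f_k=\max_\tau G(k,\tau)$ for all $k$.

The possible continuations and their costs depend only on the last DP-cell, the vector $\alpha^{(i)}$, the next job to be treated, and the table $G$. Each finite entry of $G$ is an integer in $[-mT,T]$. So the cheapest composition is a shortest path in an acyclic graph with $T^{O(1/\epsilon+m(2K+2)^m)}$ vertices. The bound follows from $K=2^{O(m/\epsilon)}$.
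\end{proof}

Our algorithm takes the cheapest solution stored in a DP-cell $(0,[0,T),0,0,f)$ with $f_0=0$. The condition $f_0=0$ is exactly \eqref{eq:horn}. So Lemma~\ref{lem:horn} turns this solution into a slot schedule of no larger cost, which we output.

\begin{lemma}\label{lem:ratio}
The algorithm outputs a schedule of cost at most $(1+\epsilon)\OPT$.
\end{lemma}

\begin{proof}
Fix the schedule and the decomposition from Lemma~\ref{lem:structure}. Let $I\in\cP_\ell$. By induction from left to right, the condition $\In(c)\subseteq J(I_c)$ implies that $J(I')\subseteq J(I)$ for all pieces $I'\in\cP_{\ell+1}$ inside $I$. Hence, for every piece $I=[u,v)$ we have $J(I)\subseteq J(I_v)$, and $\beta^v$ agrees with $\rem(v)$ on $J(I)$. Also $\supp(\alpha^u)=\In(u)$, so $J(I)$ is the job set of every DP-cell $(\ell,I,\alpha^u,\beta^v,f)$.

For each $\ell$ and $I=[u,v)\in\cP_\ell$ we define a solution $S(\ell,I)$ of such a DP-cell, for a suitable $f$. Its fragments will partition the work that the schedule performs on $J(I)$ during $I$, with each part lying in the window of its fragment. For $\ell=h$ we take one fragment for each slot in $I$ of each job of $J(I)$. These are at most $mK$ fragments.

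For $\ell<h$ we compose the solutions of the pieces of $\cP_{\ell+1}$ inside $I$. Starting from $u$, we repeatedly mark the farthest endpoint of such a piece within distance $\lambda_{\ell+1}$, until $v$ is marked. Any two consecutive moves advance by more than $\lambda_{\ell+1}$. Since $|I|\le K\lambda_{\ell+1}$, we mark at most $2K+1$ times. A new fragment of a job $j$ starting at $c_i$ has amount $\rem_j(c_i)-\rem_j(v)$, which is the remaining work of $j$ in $I$. If $C_j>v$, its window ends at $v$. Otherwise it ends at the first marked time $z\ge C_j$. In this case $z\le C_j+\lambda_{\ell+1}$ and $j\in L_{\ell+1}$.

The solution $S(0,[0,T))$ can be scheduled, so it has $f_0=0$. Each job pays either its exact weighted flow time at level $h$, or it lies in a set $L_\ell$ and pays at most $w_j\lambda_\ell$ more. So the cost is at most the value of the decomposition.

By \eqref{eq:deficit}, the deficits of a composition depend on the solutions of its DP-cells only through the vectors $f^{(i)}$. Induction on $h-\ell$ therefore shows that the DP-cell of $S(\ell,I)$ stores a solution that costs at most as much as $S(\ell,I)$.
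\end{proof}

Since $T\le(n/\epsilon)^{O(m/\epsilon)}$, Lemmas~\ref{lem:spread}, \ref{lem:bounded}, \ref{lem:time}, and~\ref{lem:ratio} give our main result after rescaling $\epsilon$.

\begin{theorem}
For every $m\in\N$ and $\epsilon\in(0,1]$ there is a deterministic $(1+\epsilon)$-approximation algorithm for minimizing weighted flow time on $m$ identical machines with preemption and migration. Its running time is $n^{2^{O(m^2/\epsilon)}}$ times a polynomial in the encoding length of the input.
\end{theorem}

\end{document}
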